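\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[round]{natbib}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumptionA}{Assumption}
\newtheorem{assumptionB}{Assumption}
\renewcommand{\theassumptionA}{A\arabic{assumptionA}}
\renewcommand{\theassumptionB}{B\arabic{assumptionB}}

\title{Block Cumulant Learning for\\ Large, Overcomplete, and Polynomial Latent Variable Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
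\maketitle

\begin{abstract}
Generative models describe data as a nonlinear image of hidden Gaussian factors, but few of them can provably be learned in polynomial time. For polynomial generators, known algorithms cover quadratic maps and odd-degree maps of bounded tensor rank. With $q$ factors and degree $\omega$, they need at least of order $q^\omega$ observed features. We show that a random homogeneous generator of any fixed degree can be learned in polynomial time from only $q^\gamma$ features, for every $\gamma>0$. The factors may therefore far outnumber the features. Our method, \textit{Block Cumulant Learning} (BCL), recovers the coefficients up to a rotation with vanishing relative error, and tolerates noise as strong as the signal. We prove a matching lower bound in the noisy model: the sample complexity is $q^{\Theta(1/\gamma)}$, and no polynomial sample size suffices with $q^{o(1)}$ features. Finally, we show that every noiseless generator whose coordinates span the forms of degree $\omega$ can be learned to any accuracy in polynomial time. This removes the restrictions on degree and rank from the smoothed analysis of Chen, Li, Li and Zhang.

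\textit{Keywords: Generative models, Nonlinear factor analysis, Polynomial transformations, Method of moments, Tensor networks, Sample complexity.}
\end{abstract}

\section{Introduction}

Complex data are often modelled by passing simple hidden variables through a nonlinear map. Statisticians know this construction as nonlinear factor analysis \citep{YA}, and in machine learning it underlies variational autoencoders and adversarial networks \citep{KW,GAN}. Learning the map is difficult for two reasons. First, its input is never observed, so regression methods do not apply. Second, the likelihood is an integral over the latent space, which is expensive to evaluate when there are many factors. In the worst case, even generators with one hidden layer are hard for statistical query algorithms \citep{CLL}.

Polynomial maps are the basic test case. After early work of \citet{LD} on structured instances, \citet{CLLZ} asked when a high-dimensional polynomial transformation of a Gaussian vector can be learned efficiently. They gave sum-of-squares algorithms for two classes of smoothed, that is, randomly perturbed, generators with $q$ factors and $p$ features. The first consists of quadratic maps with $q=\tO(\sqrt p)$. The second consists of maps of odd degree $\omega$ whose coefficient tensors have bounded rank $r$, with $q=\tO(p^{c/(\omega r)})$. In a related direction, \citet{Ahuja} showed that the factors are identifiable up to an affine map when the coefficient matrix has full column rank, without a bound on the running time.

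These results leave two gaps. To our knowledge, no polynomial-time algorithm is known for general coefficient tensors in any degree $\omega\ge3$, however many features are observed. Moreover, none is known for random generators, even quadratic ones, when the features are polynomially fewer than the monomials of degree $\omega$. In that regime linear combinations of the features reach only a vanishing fraction of the polynomials in the factors.

We address both gaps. The methods of this paper
\begin{enumerate}
\item Learn a random generator of any fixed degree $\omega\ge2$ in polynomial time, with vanishing relative error, as soon as $p\ge q^\gamma$ for some $\gamma>0$ (Theorem \ref{th:upper});
\item Use $q^{O(1/\gamma)}$ observations, an exponent whose order is optimal in the noisy model (Theorem \ref{th:lower});
\item Learn noiseless smoothed generators of every degree and rank to any accuracy, as soon as $p$ reaches the number of monomials (Theorem \ref{th:span}).
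\end{enumerate}

The main idea is as follows. A joint cumulant of the features is a sum over connected graphs, with a coefficient tensor at each vertex. All graphs contribute equally in Frobenius norm, so none dominates. If we split the vertices into two blocks and read the cumulants as a matrix, however, the graphs with the fewest edges between the blocks dominate in spectral norm. For odd degree one edge can join the blocks, and the leading singular vectors give a copy of the latent space. For even degree two edges are needed, and we obtain a copy of the symmetric $q\times q$ matrices in an unknown basis. We then find that basis from a noisy multiplication table.

Several ingredients come from earlier work. Splitting features into views and whitening them is standard in the method of moments \citep{AGHKT}. Higher moments are known to allow polynomially many components in mixture models \citep{ABGRV,BCMV}. Spectral methods built from tensor networks were developed by \citet{MW}, and norm bounds in terms of cuts come from the theory of graph matrices and matrix chaoses \citep{AMP,BLNH}.

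Section \ref{sec:method} defines the model and the estimator, Section \ref{sec:theory} states the guarantees, and Section \ref{sec:concl} lists what remains open. All proofs are in the appendices.

\section{Method}\label{sec:method}

\subsection{The model}

Fix a degree $\omega\ge2$ and let $q\ge2$. Let $V$ be the space of symmetric tensors in $(\R^q)^{\otimes\omega}$ with the Frobenius inner product. Its dimension is $N=\binom{q+\omega-1}{\omega}$. We observe
\begin{equation}\label{eq:model}
X_{i,j}=f_j(Z_i)+\epsilon_{i,j},\qquad f_j(z)=\ip{T_j}{z^{\otimes\omega}},\qquad i=1,\dots,n,\quad j=1,\dots,p,
\end{equation}
where the factors $Z_i\sim\mathcal N(0,I_q)$ are independent and hidden. The integers $q$ and $\omega$ are known, and $T=(T_1,\dots,T_p)\in V^p$ is unknown. For an orthogonal matrix $O$, the tuple $O\cdot T=(O^{\otimes\omega}T_j)_j$ gives the same distribution as $T$. We therefore use the loss
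$$
\mathcal L(\hat T,T)=\min_{O}\frac{\|\hat T-O\cdot T\|_F}{\|T\|_F}.
$$

\begin{assumptionA}[Random generator]\label{A1}
The $T_j$ are independent standard Gaussian vectors in $V$, independent of the factors.
\end{assumptionA}

\begin{assumptionA}[Errors]\label{A2}
The errors $\epsilon_{i,j}\sim\mathcal N(0,\sigma_j^2)$ are independent of each other, of the factors and of $T$. The unknown variances satisfy $0\le\sigma_j^2\le q^\omega$.
\end{assumptionA}

Under Assumption \ref{A1} we may write $f_j(z)=\ip{G_j}{z^{\otimes\omega}}$, where $G_j$ has independent $\mathcal N(0,1)$ entries and $T_j$ is its symmetrization. The variance of $f_j(Z_i)$ is then about $q^\omega$. Assumption \ref{A2} thus ranges from the noiseless model to noise as strong as the signal.

\subsection{Estimation}

Suppose that $p\ge q^\gamma$ with $0<\gamma\le1$. Put $s=\lceil q^{\gamma/2}\rceil$ and let $m$ be the least odd integer with $m\ge1+4/\gamma$, so that
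\begin{equation}\label{eq:sm}
s\le q,\qquad s^{m-1}\ge q^2 .
\end{equation}
We divide the features into disjoint \emph{groups} of size $s$, leaving fewer than $s$ unused. A \emph{block} is a set of $m$ groups. For a set $\cS$ of $k$ groups, consider the joint cumulants, given $T$, of $k$ features taken one from each group. We write $K(\cS)$ for this array multiplied by $(sq^{\omega/2})^{-k/2}$, and $\hat K(\cS)$ for its version computed from the sample moments. The indices of a block are merged into one index. For example, $K(A,A')$ is an $s^m\times s^m$ matrix when $A$ and $A'$ are disjoint blocks.

If $\omega$ is odd, let $\ell=1$ and $\cH=\R^q$. If $\omega$ is even, let $\ell=2$ and let $\cH$ be the space of symmetric $q\times q$ matrices. In both cases put $D=\dim\cH$ and $u=\omega/\ell$, so that $V\subset\cH^{\otimes u}$. We write $\|\cdot\|$ for the spectral norm, and $\tO$, $\tO_p$ for orders up to a power of $\log q$. The estimator rests on the next lemma.

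\begin{lemma}[Low-rank approximation]\label{lem:approx}
To each block $A$ one can attach a linear map $W_A:\cH\to\R^{s^m}$ with the following properties. The operator $\Sigma=\E W_A^\top W_A$ does not depend on $A$, and satisfies $\Sigma\succeq I$ and $\|\Sigma\|=\tO(1)$. For disjoint blocks $A,A'$,
$$
\|W_A^\top W_A-\Sigma\|+\|\ell q^{\ell/2}K(A,A')-W_AW_{A'}^\top\|=\tO_p(s^{-1/2}).
$$
\end{lemma}

\subsection{Computational Algorithm}

We reserve disjoint blocks $A_0,A_1,\dots,A_{\max(u,3)}$ and call the other groups \emph{targets}. For an array $K$, the notation $K[R_1,R_2,\dots]$ means that $R_i^\top$ is applied to the index of block $A_i$. BCL has four steps.
\begin{enumerate}
\item Put $M_i=\ell q^{\ell/2}\hat K(A_0,A_i)$ for $i\ge1$. Let $U$ hold the top $D$ left singular vectors of $M_1$, and let $\Lambda$ be the diagonal matrix of their singular values. Set $R_i=M_i^\top U\Lambda^{-3/2}$.
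\item For each target group $B$, define tensors $\hat\Theta_b\in(\R^D)^{\otimes u}$ by
$$
(\hat\Theta_b)_{b\in B}=\frac{\ell^u\sqrt{s}\,q^{\omega/2}}{\omega!}\,\hat K(B,A_1,\dots,A_u)[R_1,\dots,R_u].
$$
\item Choose an isometry $\hat J:\cH\to\R^D$. For odd $\omega$ take the identity. For even $\omega$ use Section \ref{sec:ring}.
\item Let $P_0$ be the orthogonal projection of $(\R^q)^{\otimes\omega}$ onto the traceless symmetric tensors. Return $\hat T_b=P_0(\hat J^{-1})^{\otimes u}\hat\Theta_b$ for the features in target groups, and $\hat T_b=0$ for the $O(s)$ other features.
\end{enumerate}
Running times are counted in real arithmetic, with singular value decompositions taking polynomial time.

\subsection{Connection with Tensor Ring Decomposition}\label{sec:ring}

Let $\omega$ be even. Step 1 identifies $\cH$ with $\R^D$ through an unknown isometry $J$. We need $J$ up to a map $\Ad_O:x\mapsto OxO^\top$. The extra information comes from the product $L_xy=xy+yx$ on $\cH$, whose table is $\ip{L_xy}{z}=2\tr(xyz)$. To estimate it, put
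$$
\hat Y=2q^{3/2}\hat K(A_1,A_2,A_3)[R_1,R_2,R_3],\qquad e=\omega m\,R_1^\top\hat K(A_1).
$$
For $g\in\R^D$, let $\hat Y(g)$ be the matrix obtained by contracting the first index with $g$, and let
\begin{equation}\label{eq:Lhat}
\hat L_g=\text{the symmetric part of }\ \hat Y\big(g-\ip ge e\big)+2q^{-1/2}\ip ge I_D .
\end{equation}

Recovering matrices from their inner products and the traces of their triple products is the tensor ring decomposition problem of \citet{CLLZ}. Their error bound loses powers of $q$, whereas our table is accurate only to an arbitrarily small power of $q$. The next result tolerates such errors.

\begin{proposition}[Recovery of the matrix product]\label{prop:jordan}
Fix $0<a\le1/10$ and put $\delta=q^{-a}$. Suppose that we are given a linear map $g\mapsto\hat L_g$ from $\R^D$ to symmetric $D\times D$ matrices such that, for an unknown isometry $J:\cH\to\R^D$,
\begin{equation}\label{eq:oracle}
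\|\hat L_{Jx}-JL_xJ^{-1}\|_F\le\delta\sqrt q\,\|x\|_F\qquad\text{for all }x\in\cH .
\end{equation}
A randomized polynomial-time algorithm returns an isometry $\hat J$ such that, with probability tending to one, $\min_O\|\hat J-J\Ad_O\|_F=O(\delta^{1/8}q\log q)$.
\end{proposition}

Note that $\|J\|_F\asymp q$. BCL applies the proposition to \eqref{eq:Lhat} with $a=\gamma/10$. \citet{Kitaev} proved a dimension-free stability theorem for approximate $C^*$-algebras, with errors measured in the algebra norm. Like that work, we follow the classical route through a minimal projection and must keep errors from accumulating. Our hypothesis concerns Frobenius norms and needs a separate argument.

\section{Theoretical properties}\label{sec:theory}

\subsection{Asymptotic theory}

In this subsection $q\to\infty$ with $\omega$ and $\gamma$ fixed. Probabilities are taken over the generator, the data and the algorithm.

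\begin{theorem}\label{th:upper}
There is an absolute constant $C$ such that the following holds for all $\omega\ge2$ and $0<\gamma\le1$. Under Assumptions \ref{A1} and \ref{A2}, if $p\ge q^\gamma$ and $n\ge q^{C\omega^2/\gamma}$, then BCL runs in time $O(pn\,q^{C\omega})$ and
$$
\mathcal L(\hat T,T)=O_p(q^{-\gamma/100}).
$$
\end{theorem}

We have not optimized the constant $100$. The dependence of the sample size on $\gamma$, on the other hand, cannot be improved, even with unlimited computation.

\begin{theorem}\label{th:lower}
Let $\omega\ge2$ and $0<\gamma\le1/24$. Let Assumptions \ref{A1} and \ref{A2} hold with $\sigma_j^2=q^\omega$ for all $j$. If $p\to\infty$, $p=O(q^\gamma)$ and $n\le q^{1/(12\gamma)}$, then every estimator satisfies
$$
\mathbb P\big(\mathcal L(\hat T,T)\le1/2\big)\to0 .
$$
\end{theorem}

Together the theorems say when a noisy random generator with a growing number of features can be learned efficiently. If $\log p/\log q$ is bounded away from zero, polynomial time suffices. If it tends to zero, no polynomial number of observations suffices.

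\subsection{Identifiability}

With more features, we can drop the randomness of the generator and reach any accuracy at fixed $q$.

\begin{assumptionB}[Spanning generator]\label{B1}
The tensors $T_1,\dots,T_p$ are fixed and span $V$, and the errors in \eqref{eq:model} are zero.
\end{assumptionB}

\begin{theorem}[Efficient identification]\label{th:span}
For each $\omega\ge2$ there are a constant $C_\omega$ and an algorithm, with running time polynomial in $n,p,q$, such that the following holds for all $\eta,\beta\in(0,1)$. Under Assumption \ref{B1}, if $n\ge(q/(\eta\beta))^{C_\omega}$, then with probability at least $1-\beta$ there is an orthogonal $O$ with
$$
\|\hat T_j-O^{\otimes\omega}T_j\|_F\le\eta\|T_j\|_F\qquad\text{for all }j .
$$
\end{theorem}

If $p\ge N$, the spanning condition holds almost surely after any Gaussian perturbation of the entries of the $T_j$. It also holds almost surely when $T_j=\sum_{k\le r}v_{j,k}^{\otimes\omega}$ and the vectors $v_{j,k}$ are perturbed, for every $r\ge1$. Indeed, $\det(T_1,\dots,T_N)$ is a nonzero polynomial in these vectors, because the tensors $v^{\otimes\omega}$ span $V$. These are the two smoothing schemes of \citet{CLLZ}. For Gaussian factors, Theorem \ref{th:span} therefore extends both of their learning theorems to all degrees and ranks, with a sample size that does not depend on the size of the perturbation.

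\section{Conclusions}\label{sec:concl}

Polynomial generators of every fixed degree can be learned in polynomial time without a low-rank structure. For random generators the number of monomials is no barrier: any power of the latent dimension is enough features, and under noise fewer features cannot suffice.

Three questions remain. First, the bound of Theorem \ref{th:upper} vanishes as $q$ grows, but not as $n$ grows with $q$ fixed. We do not prove recovery to arbitrary accuracy when $p<N$. Second, that theorem uses a fully random generator, and we do not know whether a small perturbation suffices. Third, the proof of Theorem \ref{th:lower} uses the noise, and the noiseless model might need fewer observations.

\appendix

\section{Proofs for the asymptotic theory}

\subsection{Notation}

Constants in $\lesssim$ and $O(\cdot)$ depend only on $\omega$, $\gamma$ and $a$, and $q$ is large. We use two standard facts on symmetric matrices \citep{Bhatia}. For Lipschitz $\chi$ we have $\|\chi(S)-\chi(S')\|_F\le\mathrm{Lip}(\chi)\|S-S'\|_F$. For $S,S'\succeq0$ we have $\|S^{1/2}-S'^{1/2}\|\le\|S-S'\|^{1/2}$.

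Regard each group in a set $\cS$ as a vertex with $\omega$ numbered half-edges. A \emph{diagram} $\pi$ pairs some half-edges into edges, with loops allowed. The remaining half-edges are ordered and called \emph{legs}. For $S\subset\cS$, let $\cut(S)$ be the number of edges leaving $S$ plus the number of legs in $S$. This number is even when $\omega$ is even. Hence, in a connected diagram,
\begin{equation}\label{eq:cut}
\cut(S)\ge\ell\qquad\text{whenever }\emptyset\ne S\ne\cS .
\end{equation}

The value of $\pi$ is an array indexed by a feature $a_v$ from each group $v$ and a label in $\{1,\dots,q\}$ on each leg. To compute it, place $G_{a_v}$ at $v$ and sum over a label on each edge. We allow the size $s_v$ of a group to be $s$ or $1$. Distinct labelings give distinct multilinear monomials in the Gaussian entries, and these are orthonormal. So the expected squared Frobenius norm of the value is $q^{\#\text{edges}+\#\text{legs}}\prod_vs_v$. Let $M_\pi$ be the value divided by the square root of this number.

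The errors do not affect joint cumulants of distinct features. The formula of \citet{LS} for cumulants of products, applied to Gaussian variables, gives
\begin{equation}\label{eq:wick}
K(\cS)=\sum_{\pi\text{ connected, without legs}}M_\pi .
\end{equation}
All sets $\cS$ below have bounded size, so all sums over diagrams have boundedly many terms.

\subsection{Norm lemmas}

For $A\subset\cS$, let $\|M\|_A$ be the spectral norm of an array $M$ whose rows are indexed by the groups in $A$, and whose columns carry all other indices.

\begin{lemma}\label{lem:flat}
For every fixed $t\ge1$,
$$
(\E\|M_\pi\|_A^t)^{1/t}=\tO\Big(\max_{S\subset\cS}\ q^{-\cut(S)/2}\prod_{v\in S\triangle A}s_v^{-1/2}\Big).
$$
\end{lemma}

\begin{proof}
The matrix is linear in each of $|\cS|$ independent standard Gaussian vectors, one for each group. We use the iterated noncommutative Khintchine inequality (\citealp{HP}; \citealp[Theorem 2.4]{BLNH}). It bounds the expected norm of such a matrix, up to a power of the logarithm of the dimensions, by the largest norm of a flattening of its coefficient tensor. A flattening adds the Gaussian indices of a set $S$ of groups to the rows, and the other Gaussian indices to the columns.

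Before normalization, each flattening is a Kronecker product with one factor for each feature index, edge and leg. Each such index occurs twice. If the two occurrences lie on opposite sides, the factor is an identity matrix. Otherwise it is a vector whose squared norm is the range of the index. The first case occurs for the indices counted by $\cut(S)$, and for $a_v$ with $v\in S\triangle A$. Normalizing proves the case $t=1$. Moments of the norm of a Gaussian chaos of fixed degree are equivalent \citep[Chapter 3]{dlPG}, which gives the general case.
\end{proof}

For a block $A$, define
$$
W_A=q^{\ell/2}\sum_{\pi\text{ connected on }A\text{, with }\ell\text{ legs}}M_\pi .
$$
The sum is nonempty: since $\omega m-\ell$ is even, a path through $A$ can be completed to such a diagram. Each row of $W_A$ lies in $\cH$, because both orders of the legs occur when $\ell=2$.

Let $\pi$ be a connected diagram without legs on a set that contains $A$ and a second, disjoint block. In every fixed moment we have
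\begin{align}
\|W_A\|&=\tO(1),\qquad \|M_\pi\|_A=\tO(q^{-\ell/2}),\label{eq:norms}\\
\|M_\pi\|_A&=\tO(q^{-\ell/2}s^{-1/2})\qquad\text{if }\cut(A)>\ell .\label{eq:small}
\end{align}
Moreover, \eqref{eq:norms} remains true if one group has size $1$. To see this, apply Lemma \ref{lem:flat}. By \eqref{eq:cut}, a set $S$ either has $\cut(S)\ge\ell$ or differs from $A$ by a whole block, and the second case is handled by \eqref{eq:sm}. In \eqref{eq:small}, the choice $S=A$ gains a further factor $q^{-1/2}$, and every other choice gains $s^{-1/2}$.

The second lemma is the symmetrization argument of \citet{Rudelson}, applied to one group at a time.

\begin{lemma}\label{lem:conc}
Let $Y$ be a matrix of dimensions $q^{O(1)}$ that is a function of the Gaussian tensors of boundedly many groups. Suppose that for each of these groups $v$ we can write $Y=s^{-1}\sum_{a\in v}Y_{v,a}$, where the terms are independent given the other groups and $\E\|Y_{v,a}\|^2\le b^2$. Then $\E\|Y-\E Y\|=\tO(bs^{-1/2})$.
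\end{lemma}

\begin{proof}
Let $\E_v$ average over group $v$. Conditional symmetrization and the matrix Khintchine inequality give
$$
\E\|Y-\E_vY\|\lesssim s^{-1}\sqrt{\log q}\;\E\Big(\sum_a\|Y_{v,a}\|^2\Big)^{1/2}\le b\sqrt{\log q/s}.
$$
Telescoping and Jensen's inequality give $\E\|Y-\E Y\|\le\sum_v\E\|Y-\E_vY\|$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:approx}}

The rows of $W_A$ with $a_v=a$ form $s^{-1/2}$ times the version of $W_A$ in which group $v$ has size $1$. Hence \eqref{eq:norms} and Lemma \ref{lem:conc} give $\|\Sigma\|=\tO(1)$ and $\E\|W_A^\top W_A-\Sigma\|=\tO(s^{-1/2})$.

Rotating all the $G_j$ preserves their law and rotates the legs. Thus $\Sigma$ commutes with the action of the orthogonal group on $\cH$. By Schur's lemma it is scalar if $\ell=1$. If $\ell=2$, it is scalar on the traceless matrices and on the span of $I$. Test these scalars on $x=e_1$, on $x=(e_1e_2^\top+e_2e_1^\top)/\sqrt2$ and on $x=I/\sqrt q$, respectively. The entries of $W_Ax$ are sums of orthonormal monomials with nonnegative coefficients. One diagram, with its $\ell$ orders of the legs, already gives $\E\|W_Ax\|^2\ge1$. So $\Sigma\succeq I$.

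Now split \eqref{eq:wick} for $K(A,A')$ according to $\cut(A)$. If $\cut(A)=\ell$, the restriction of the diagram to $A$ is connected, since each of its components has cut at least $\ell$. The same holds for $A'$. Conversely, joining the legs of two connected diagrams in order produces each such diagram $\ell$ times. These terms therefore sum to $\ell^{-1}q^{-\ell/2}W_AW_{A'}^\top$. The other terms are bounded by \eqref{eq:small}. \qed

\subsection{Proof of Proposition \ref{prop:jordan}}

The algorithm uses only $\hat L$ and the inner product, so in the analysis we identify $\R^D$ with $\cH$ through $J$. If $x$ has eigenvalues $\lambda_i$, then $L_x$ has eigenvalues $\lambda_i+\lambda_j$ for $i\le j$. Hence
\begin{equation}\label{eq:LF}
\|L_x\|_F^2=(q+2)\|x\|_F^2+(\tr x)^2\le4q\|x\|_F^2 .
\end{equation}
Put $\theta=\delta^{1/8}$. Call a plane in $\cH$ \emph{$r$-good} if each of its unit vectors is within $10\sqrt\theta$ of a matrix of rank at most $r$. We will find such a plane and then reduce $r$ geometrically. The tolerance $10\sqrt\theta$ stays the same in every round.

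\paragraph{Step 1: counting eigenvalues.}
Let $\|x\|_F=1$, and let $t>0$ be such that $\nu=t^{-2}\lesssim\theta^2q$. Let $r_x(t)\le\nu$ be the number of eigenvalues of $x$ above $t$. Let $\chi_t$ equal $0$ below $t$ and $1$ above $2t$, and be linear in between. Put $h=\chi_t(x)$ and $F=\chi_t(\hat L_x)$. We have
$$
|\chi_t(\lambda+\mu)-\chi_t(\lambda)-\chi_t(\mu)|\le4\nu|\lambda\mu| .
$$
Indeed, the left side vanishes if $|\lambda|,|\mu|\le t/2$, and it is always at most $2\min(|\lambda|,|\mu|)/t$. It follows that $\|\chi_t(L_x)-L_h\|_F\le4\nu$. Together with \eqref{eq:oracle}, this gives
\begin{equation}\label{eq:FL}
\|F-L_h\|_F\lesssim\theta\sqrt{\nu q}.
\end{equation}
By \eqref{eq:LF} and $0\le\tr h\le\nu$, the computable number $\phi_t(x)=\|F\|_F^2/q$ equals $\|h\|_F^2+O(\theta\nu)$. Therefore
\begin{equation}\label{eq:phi}
r_x(2t)-O(\theta\nu)\le\phi_t(x)\le r_x(t)+O(\theta\nu).
\end{equation}

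\paragraph{Step 2: producing a plane.}
Suppose in addition that $r_1:=r_x(2t)\ge2$ and $r_1\gtrsim\nu/\log^2q$. Define a linear map $\cA$ from $\cH$ to operators, equipped with the Frobenius norm, by $\cA y=F\hat L_yF/\sqrt q$. We claim that its top two right singular vectors span an $r'$-good plane with
\begin{equation}\label{eq:rprime}
r'\le r_x(t)+O(\theta\nu).
\end{equation}

We first show that both singular values are at least $1/2$. Let $P_1$ project onto the eigenvectors of $x$ with eigenvalue above $2t$. Let $y_1,\dots,y_d$ be an orthonormal basis of $P_1\cH P_1$, where $d=r_1(r_1+1)/2\ge3$. Since $\sum_ky_k^2=\frac{r_1+1}2P_1$, every operator $E$ on $\cH$ satisfies $\sum_k\|L_{y_k}E\|_F^2\le4r_1\|E\|_F^2$. Using $\|F\|\le1$, $\|L_h\|\le2$ and \eqref{eq:FL}, we get
$$
\sum_{k}\|\cA y_k-L_hL_{y_k}L_h/\sqrt q\|_F^2\lesssim r_1\theta^2\nu+d\delta^2=o(d).
$$
Take $y\in P_1\cH P_1$, $v$ in the range of $P_1$ and $w\in\ker h$. Then $L_hL_yL_h$ sends $vw^\top+wv^\top$ to $(yv)w^\top+w(yv)^\top$. Hence $\|L_hL_yL_h\|_F^2\ge(q-\nu)\|y\|_F^2$. By Mirsky's inequality, all but $o(d)$ of the $d$ singular values of $\cA$ on $P_1\cH P_1$ are at least $1/2$. At least two of them are, as $d\ge3$.

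We next locate the singular vectors. Let $(b_k)$ be an orthonormal basis of $\cH$. For an operator $E$ on $\cH$, define a map $\Phi_E$ on $\R^q$ by $\Phi_Ew=((Eb_k)w)_k/\sqrt q$, so that $\|\Phi_E\|_F=\|E\|_F/\sqrt q$. For $w\in\ker h$,
$$
\|\Phi_{L_h}w\|^2=\frac1q\sum_k\|hb_kw\|^2\le\frac{\|h\|_F^2\|w\|^2}{q}\lesssim\theta^2\|w\|^2 .
$$
By \eqref{eq:FL}, the map $\Phi_{F-L_h}$ has $O(\theta\nu)$ singular values above $\sqrt\theta/2$. So there is a projection $Q$ with $\|\Phi_FQ\|\le\sqrt\theta$ such that the rank $r'$ of $P=I-Q$ satisfies \eqref{eq:rprime}.

Extend $L$ to all matrices $z$ by $L_zy=zy+yz^\top$; the adjoint of $L_z$ is $L_{z^\top}$. If $z=zQ$, then
$$
\|L_zF\|_F^2\le4\sum_k\|(Fb_k)z^\top\|_F^2\le4q\theta\|z\|_F^2 .
$$
Since $y-PyP=yQ+(PyQ)^\top$, we obtain $\|\cA(y-PyP)\|_F\le(4\sqrt\theta+\delta)\|y\|_F$ for all $y\in\cH$. A unit vector in the span of the top two singular vectors has the form $\cA^\top E$ with $\|E\|_F\le2$. Its distance to $P\cH P$ is thus at most $10\sqrt\theta$, which proves the claim.

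\paragraph{Step 3: the first plane.}
Draw independent standard Gaussian vectors $\xi_0,\xi_1,\xi_2$ in $\cH$. The matrix $g=\sqrt{2/q}\,\xi_0$ belongs to the Gaussian orthogonal ensemble. With probability tending to one, each of its eigenvalues is within $q^{-1/2}$ of the corresponding quantile of the semicircle law on $[-2,2]$ \citep{EYY}.

Put $\zeta=\delta^{1/5}$. Let $\chi$ equal $0$ below $4-2\zeta$ and $1$ above $4-\zeta$, and be linear in between. Let $P$ project onto the eigenvectors of $g$ with eigenvalue above $2-3\zeta$. Then $P$ has rank $O(\zeta^{3/2}q)$, the range of $\chi(L_g)$ lies in $P\cH P$, and
$$
\|\chi(L_g)\|_F\gtrsim\zeta^{3/2}q,\qquad\|\chi(\hat L_g)-\chi(L_g)\|_F\lesssim\delta q/\zeta=\delta^{1/2}\zeta^{3/2}q .
$$
Since $\|\chi(\hat L_g)\|\le1$, the two vectors $\chi(\hat L_g)\xi_k/\|\chi(\hat L_g)\|_F$, $k=1,2$, are asymptotically orthonormal. Their distances to $P\cH P$ are $O_p(\delta^{1/2})$. With probability tending to one they span an $r$-good plane with $r\lesssim\delta^{3/10}q$. The remaining steps are deterministic.

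\paragraph{Step 4: reducing the rank.}
Take an $r$-good plane with $r\lesssim\delta^{3/10}q$; the algorithm need not know $r$. Consider the pairs $(x,t)$ in which $x$ is one of $16$ equally spaced unit vectors of the plane, $t\le1$ is a power of $2$, and $\nu=t^{-2}\le\theta^2q$. Call a pair \emph{admissible} if $\phi_{2t}(x)\ge\nu/\log^2q$. The algorithm selects an admissible pair that minimizes $\phi_{t/8}(x)$.

We show that such a pair exists and that the minimum is at most $(1/2+o(1))r$. By continuity, some unit vector of the plane has positive and negative parts of equal Frobenius norm. So one of the $16$ vectors, say $x_0$, has both parts of norm at least $1/2$. Eigenvalues of modulus below $1/(4\sqrt q)$ contribute at most $1/16$ to the squared norm. Dividing the others into dyadic classes gives powers of two $t_+,t_-\le1$ with
$$
r_{\pm x_0}(4t_\pm)\gtrsim t_\pm^{-2}/\log q .
$$
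Because the plane is $r$-good, for all $t,t'>0$,
\begin{equation}\label{eq:count}
r_{x_0}(t)+r_{-x_0}(t')\le r+100\,\theta\,(t^{-2}+t'^{-2}).
\end{equation}
These two bounds give $t_\pm^{-2}\lesssim r\log q=o(\theta^2q)$. By \eqref{eq:phi}, both pairs $(\pm x_0,t_\pm)$ are admissible. By \eqref{eq:phi} and \eqref{eq:count}, their two values of $\phi_{t/8}$ sum to at most $(1+o(1))r$, as required.

For the selected pair, \eqref{eq:phi} gives $r_x(2t)\ge\nu/(2\log^2q)$. Hence every error $O(\theta\nu)$ is $o(r_x(2t))$. If $\phi_{t/2}(x)<3/2$, then $r_x(t)=r_x(2t)=1$ and $\nu\le2\log^2q$, and the algorithm stops. Otherwise $r_x(t/2)\ge2$, and we apply Step 2 with $t/4$ in place of $t$. This yields an $r'$-good plane with
$$
r'\le(1+o(1))\,r_x(t/4)\le(1+o(1))\,\phi_{t/8}(x)\le2r/3 .
$$
All the $o(1)$ terms are uniform over the rounds. No plane is $r$-good for $r<1$, so the algorithm stops after $O(\log q)$ rounds.

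\paragraph{Step 5: building the isometry.}
At the stopping time $h=vv^\top$ for a unit vector $v$. By \eqref{eq:FL}, $\|F-L_h\|_F\lesssim\tau\sqrt q$ with $\tau=\theta\log q$. The operator $L_h$ has rank $q$, and its nonzero eigenvalues are $1$ and $2$. Its range is the image of $\iota(w)=(vw^\top+wv^\top)/\sqrt2$, and $\iota$ is within $O(1)$ of an isometry onto that range in Frobenius norm.

Let $\hat x_1,\dots,\hat x_q$ be the top orthonormal eigenvectors of $F$. By the Davis--Kahan theorem in Frobenius norm \citep[Theorem 2]{YWS}, there is an orthogonal matrix $O$ with columns $w_i$ such that
$$
\sum_i\|\hat x_i-\iota(w_i)\|_F^2\lesssim\tau^2q .
$$
Direct multiplication gives
$$
L_{\iota(w)}\iota(w')=\tfrac12(ww'^\top+w'w^\top)+\ip w{w'}vv^\top+\tfrac1{\sqrt2}\big(\ip wv\iota(w')+\ip{w'}v\iota(w)\big).
$$
Over all pairs $(w_i,w_j)$, the terms after the first have total squared norm $O(q)$. Also, since $L_xy=L_yx$,
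$$
\hat L_{\hat x_i}\hat x_j-L_{\iota(w_i)}\iota(w_j)=(\hat L_{\hat x_i}-L_{\hat x_i})\hat x_j+L_{\hat x_i-\iota(w_i)}\hat x_j+L_{\hat x_j-\iota(w_j)}\iota(w_i).
$$
By \eqref{eq:oracle}, \eqref{eq:LF} and $\|\iota\|\le\sqrt2$, these differences have total squared norm $O(\tau^2q^2)$. So the computable map $y\mapsto\sum_{i,j}y_{ij}\hat L_{\hat x_i}\hat x_j$ on symmetric matrices is within $O(\tau q)$ of $\Ad_O$ in Frobenius norm. We return the nearest isometry, which at most doubles the error. \qed

\subsection{Proof of Theorem \ref{th:upper}}

Write $W_i=W_{A_i}$. For matrices, $M\approx M'$ means $\|M-M'\|=\tO_p(q^{-\gamma/8})$.

\paragraph{Step 1: sampling error.}
All fixed moments of $q^{-\omega/2}X_{i,j}$, averaged over $T$, are bounded. A cumulant is a fixed polynomial in moments. By the Marcinkiewicz--Zygmund inequality given $T$, and H\"older's inequality, a sample cumulant of order $k$ has $L^2$ error $O(q^{k\omega/2}n^{-1/2})$. Hence
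$$
\E\|\hat K(\cS)-K(\cS)\|_F^2\lesssim q^{k\omega/2}/n,\qquad k=|\cS| .
$$
We use only $k\le\max(u,3)m+1$, and $m\le7/\gamma$. For large $C$ the right side is therefore at most $q^{-6}$, which is negligible in every step below. Each array has $O(q^{C'\omega})$ entries for an absolute constant $C'$, which gives the running time.

\paragraph{Step 2: a common frame.}
By Lemma \ref{lem:approx}, $M_i\approx W_0W_i^\top$ and $\|M_1M_1^\top-(W_0W_0^\top)^2\|=\tO_p(q^{-\gamma/4})$. Taking square roots gives $(M_1M_1^\top)^{1/2}\approx W_0W_0^\top$. It follows that $W_0W_0^\top U\approx U\Lambda$, and that $\Lambda\succeq I/2$ with probability tending to one.

The map $\tilde J=\Lambda^{-1/2}U^\top W_0$ from $\cH$ to $\R^D$ then satisfies $\tilde J\tilde J^\top\approx I$. So $\tilde J\approx J$ for an isometry $J$. Moreover, $\Sigma W_0^\top U\approx W_0^\top W_0W_0^\top U\approx W_0^\top U\Lambda$. Therefore
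\begin{equation}\label{eq:frame}
R_i\approx W_iW_0^\top U\Lambda^{-3/2}\approx W_i\Sigma^{-1}J^\top,\qquad R_i^\top W_i\approx J .
\end{equation}

\paragraph{Step 3: the coefficients.}
Fix a target group $B$ and expand $K(B,A_1,\dots,A_u)$ by \eqref{eq:wick}. Suppose first that $\cut(A_i)>\ell$ for some $i$, which is possible only if $u\ge2$. Since $R_i$ has rank at most $D\le q^\ell$,
\begin{equation}\label{eq:bad}
\|M_\pi[R_1,\dots,R_u]\|_F\le q^{\ell/2}\|M_\pi\|_{A_i}\prod_{k}\|R_k\| .
\end{equation}
By \eqref{eq:small}, the factor $q^{\ell/2}\|M_\pi\|_{A_i}$ is $\tO(s^{-1/2})$ in $L^2$.

In every other diagram, each block is connected and has $\ell$ legs. The rest of the diagram is a \emph{wiring}: a pairing of these $\omega$ legs and the $\omega$ half-edges of $B$ that connects $B$ and all the blocks. For $b\in B$, place $G_b$ at $B$, so that a wiring defines a tensor with $\omega$ indices. Let $\Theta_b\in\cH^{\otimes u}$ be the sum of these tensors divided by $\omega!$. Comparing normalizations, the diagrams in question sum to the array
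$$
\frac{\omega!}{\ell^u\sqrt s\,q^{\omega/2}}\,\big((W_1\otimes\dots\otimes W_u)\Theta_b\big)_{b\in B}.
$$
The $\omega!$ wirings that join every leg to $B$ contribute exactly $T_b$ to $\Theta_b$. For odd $\omega$ there are no others, since two blocks joined to each other would form a separate component. For even $\omega$, every other wiring joins two legs. Its tensor contains a Kronecker delta and is orthogonal to all traceless tensors. Each wiring has $\omega$ edges. In both cases, therefore,
\begin{equation}\label{eq:theta}
P_0\Theta_b=P_0T_b,\qquad\E\|\Theta_b\|_F^2\lesssim q^\omega .
\end{equation}
The matrices $R_i$ are the same for all target groups. Combining \eqref{eq:frame}, \eqref{eq:bad} and \eqref{eq:theta}, and applying Markov's inequality to the sums over $B$, we obtain
\begin{equation}\label{eq:core}
\sum_b\|\hat\Theta_b-J^{\otimes u}\Theta_b\|_F^2=\tO_p(p\,q^{\omega-\gamma/4}).
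\end{equation}

\paragraph{Step 4: the product, for even $\omega$.}
We verify \eqref{eq:oracle}. Put
$$
Y=2q^{3/2}K(A_1,A_2,A_3)[W_1\Sigma^{-1},W_2\Sigma^{-1},W_3\Sigma^{-1}] .
$$
View $Y$, and also $L$, as linear maps from $\cH$ to operators equipped with the Frobenius norm. By \eqref{eq:norms} and H\"older's inequality, $\|Y\|=\tO(\sqrt q)$ in $L^2$, and this remains true if one group has size $1$. Each feature index in $Y$ is summed once, between $K$ and one $W_i$. So Lemma \ref{lem:conc} applies and gives
\begin{equation}\label{eq:Yconc}
\|Y-\E Y\|=\tO_p(\sqrt{q/s}).
\end{equation}

The diagrams in which all three blocks have cut $2$ sum to the array $q^{-3/2}\tr(x_1x_2x_3)$, where $x_i$ ranges over the rows of $W_i$. Their contribution to $Y$ is the tensor $L$ with $\Sigma^{-1}W_i^\top W_i$ applied to its three indices. The other diagrams are bounded as in \eqref{eq:bad}. Since $\|L\|_F\lesssim q^{3/2}$, Lemma \ref{lem:approx} gives $\|Y-L\|_F=\tO_p(q^{3/2}s^{-1/2})$. With \eqref{eq:Yconc}, this shows that the deterministic map $\E Y-L$ has Frobenius norm $\tO(q^{3/2}s^{-1/2})$.

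The map $\E Y-L$ commutes with rotations, and the traceless matrices form an irreducible subspace of dimension $D-1\asymp q^2$. On this subspace it is therefore a multiple of an isometry, and its spectral norm is $\tO(\sqrt{q/s})$. By \eqref{eq:Yconc}, the same bound holds in probability for $Y-L$.

Now identify $\R^D$ with $\cH$ through $J$. By \eqref{eq:norms} and \eqref{eq:frame}, $\|\hat Y-Y\|=\tO_p(q^{1/2-\gamma/8})$. It remains to treat the direction $I$. A connected diagram without legs has no bridge, because $\omega$ is even. It therefore arises from exactly $\omega m$ connected diagrams with two legs by joining the legs. Thus $W_1(I/\sqrt q)=\omega mK(A_1)$, and \eqref{eq:frame} gives $e\approx I/\sqrt q$. Since $L_{I/\sqrt q}=2q^{-1/2}I_D$, the map \eqref{eq:Lhat} satisfies
$$
\sup_{\|x\|_F=1}\|\hat L_x-L_x\|_F=\tO_p(q^{1/2-\gamma/8}).
$$
So \eqref{eq:oracle} holds with $\delta=q^{-\gamma/10}$, with probability tending to one.

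\paragraph{Step 5: conclusion.}
We have $\|T\|_F^2\asymp pq^\omega$ with probability tending to one. The $O(s)$ features outside the target groups contribute $O_p(q^{-\gamma/4})$ to the loss. The traceless tensors have codimension $O(q^{\omega-2})$ in $V$, so replacing $T_b$ by $P_0T_b$ costs $O_p(1/q)$. For odd $\omega$, the map $J$ is an orthogonal matrix, and \eqref{eq:theta} and \eqref{eq:core} complete the proof.

For even $\omega$, Proposition \ref{prop:jordan} gives an $O$ such that the isometry $E=\Ad_O\hat J^{-1}J$ of $\cH$ satisfies $\|E-I\|_F=\tO_p(q^{1-\gamma/80})$. It is built from the reserved blocks alone, so it is independent of the target tensors $G_b$.

Write $\Theta_b$ as a matrix $H$ whose rows correspond to one of its $u$ factors $\cH$. The operator $\E HH^\top$ commutes with rotations and has trace $O(q^\omega)$. Its eigenvalue on the traceless matrices is thus $O(q^{\omega-2})$. Contracting this factor with $I$ merges two edges of each wiring into one. So its eigenvalue on $I/\sqrt q$ is also $O(q^{\omega-1}/q)$. Applying $E$ to one factor at a time, we find
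$$
\E\big[\|(E^{\otimes u}-I)\Theta_b\|_F^2\,\big|\,E\big]\lesssim q^{\omega-2}\|E-I\|_F^2 .
$$
The projection $P_0$ commutes with rotations. With \eqref{eq:theta} and \eqref{eq:core}, this gives $\|O\cdot\hat T-T\|_F=\tO_p(q^{-\gamma/80})\|T\|_F$. \qed

\subsection{Proof of Theorem \ref{th:lower}}

We show that the law of an observation is determined, to high accuracy, by $O(q)$ numbers. The expansion below uses the iterated integration by parts of \citet{NP}, in the manner of the Stein expansions of \citet{Barbour}. Put $k_0=\lfloor1/\gamma\rfloor$, so that $p^{k_0}\lesssim q$.

\paragraph{Step 1: the coefficients of the expansion.}
For fixed $T$, write $q^{-\omega/2}f_j(Z)=\mu_j+F_j$ with $F_j$ centered. Let $\mathcal D=z\cdot\nabla-\Delta$, which is invertible on polynomials modulo constants. Define
$$
\Gamma_j=F_j,\qquad\Gamma_{j_1\dots j_k}=\ip{\nabla\mathcal D^{-1}\Gamma_{j_1\dots j_{k-1}}}{\nabla F_{j_k}},\qquad c_\bj=\E_Z\Gamma_\bj .
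$$
The numbers $c_{jj'}$ form the covariance matrix of $F$. For smooth $\psi$ with bounded derivatives, Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
\E_Z[\Gamma_\bj\psi(F)]=c_\bj\E_Z\psi(F)+\sum_j\E_Z[\Gamma_{\bj j}\,\partial_j\psi(F)].
\end{equation}

Let $\bj$ have length $k\ge2$. Then $q^{k\omega/2}\Gamma_\bj$ is a linear combination of connected diagrams on $G_{j_1},\dots,G_{j_k}$ whose legs are contracted with $Z$. The coefficients depend only on $k$ and $\omega$. This follows by induction, because $z\cdot\nabla$ multiplies a diagram by its number of legs and $\Delta$ joins pairs of legs. So $q^{k\omega}\E_Z\Gamma_\bj^2$ is a combination of diagrams with $2k$ vertices, $k\omega$ edges, no legs and at most two components.

Average such a diagram over the $G_j$ by Wick's formula. Each term matches the vertices in $k$ pairs and identifies corresponding half-edges. The edges then form cycles, and each cycle gives a factor $q$. A cycle with $d$ edges meets at most $d$ pairs. The cycles connect the $k$ pairs into at most two components, so the sum of $d-1$ over the cycles is at least $k-2$. There are thus at most $k\omega-k+2$ cycles, and $\E\Gamma_\bj^2\lesssim q^{2-k}$.

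Put $S_k=\sum_{|\bj|=k}(\E_Z\Gamma_\bj^2)^{1/2}$. For $k\ge3$ we get $\E S_k\lesssim p^kq^{1-k/2}\lesssim q^{-k/8}$. Call $T$ \emph{typical} if $S_k\le q^{-k/10}$ for $3\le k\le k_0+1$, and all $|\mu_j|$ and $|c_{jj'}|$ are at most $q$. By Markov's inequality, $T$ is typical with probability tending to one. Divide the typical $T$ into \emph{cells} by rounding all $\mu_j$, and all $c_\bj$ with $|\bj|\le k_0$, to multiples of $\rho=q^{-k_0}$. There are $\exp(O(q\log q))$ cells.

\paragraph{Step 2: generators in one cell have close laws.}
Let $\xi$ be a centered Gaussian vector with the covariance of $F$, and put $\psi_t(x)=\E\psi(\sqrt t\,x+\sqrt{1-t}\,\xi)$. Then
$$
2t\,\partial_t\psi_t=x\cdot\nabla\psi_t-\sum_{j,j'}c_{jj'}\partial_{jj'}\psi_t,\qquad\partial_\bj\psi_t=t^{|\bj|/2}(\partial_\bj\psi)_t .
$$
Evaluate at $F$, apply \eqref{eq:ibp} repeatedly, and integrate over $t$. This gives
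\begin{equation}\label{eq:stein}
\E_Z\psi(F)=\E\psi(\xi)+\sum_{3\le|\bj|\le k_0}\frac{c_\bj}2\int_0^1t^{|\bj|/2-1}\,\E_Z(\partial_\bj\psi)_t(F)\,dt+R,
\end{equation}
where $|R|\le S_{k_0+1}\max_{|\bj|=k_0+1}\|\partial_\bj\psi\|_\infty$.

Let $F$ and $F'$ come from two generators in one cell. Let $\Delta_d$ be the supremum of $|\E\psi(F)-\E\psi(F')|$ over smooth $\psi$ whose partial derivatives of orders $0,\dots,d$ are bounded by $1$. This class is preserved by $\psi\mapsto\psi_t$. For $d\ge2$, Gaussian interpolation shows that exchanging the two covariance matrices changes $\psi_t$ by at most $p^2\rho$. Subtracting the two versions of \eqref{eq:stein} therefore gives
$$
\Delta_{d+k_0}\lesssim q^{-3/10}\Delta_d+p^{k_0}\rho+q^{-k_0/10}.
$$
Starting from $\Delta_2\le2$ and iterating $k_0$ times, we get $\Delta_{2+k_0^2}\lesssim q^{-k_0/10}$.

A rescaled observation is $\mu+F+\epsilon$ with $\epsilon\sim\mathcal N(0,I_p)$. For measurable $g$ with $|g|\le1$, each partial derivative of $\psi(x)=\E g(\mu+x+\epsilon)$ is bounded by a constant that depends only on its order. Changing $\mu$ within a cell costs at most $p\rho$ in total variation. So the two laws of one observation are within $O(q^{-k_0/10})$ in total variation. Since $k_0/10>1/(12\gamma)$, the two laws of the whole sample are within $o(1)$.

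\paragraph{Step 3: counting.}
Fix $\Theta\in V^p$. If $\mathcal L(\Theta,T)\le1/2$, then some rotation of $\Theta$ makes an angle with $T$ whose cosine is at least $\sqrt3/2$. Take a $1/(4\omega)$-net of the orthogonal group in spectral norm, of size $\exp(O(q^2))$. For some rotation in the net, the cosine is at least $1/2$. The direction of $T$ is uniform on a sphere in dimension $pN$, so the bound for spherical caps gives
$$
\mathbb P\big(\mathcal L(\Theta,T)\le1/2\big)\le\exp\big(O(q^2)-pN/8\big).
$$
By Step 2, at a cost $o(1)$ we may generate the data from a fixed representative of the cell of $T$. For each representative, the output of the estimator is independent of $T$. Summing over the cells bounds the probability of success by $o(1)+\exp(O(q^2)-pN/8)$. This tends to zero, because $N\ge q^2/2$ and $p\to\infty$. \qed

\section{Proof of Theorem \ref{th:span}}

We recover the factors of some observations and then regress on them. The first step diagonalizes a higher moment of the whitened data, as \citet{Cardoso} does for independent components.

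\paragraph{Step 1: a population identity.}
Let $\psi(z)\in\R^N$ list an orthonormal basis of the forms of degree $\omega$ under the Gaussian measure. For odd $k$ and independent standard Gaussian $Z,Z'$, put
$$
S=\E\big[\ip{\psi(Z)}{\psi(Z')}^k\,\psi(Z)\psi(Z')^\top\big].
$$
The forms split into spherical harmonics of degrees $l=\omega,\omega-2,\dots$, of dimensions $d_l\asymp q^l$. Let $C_l$ be the Gegenbauer polynomials with $C_l(1)=1$, put $\kappa=\sum_ld_lC_l$, and let $t$ be the cosine of the angle between $Z$ and $Z'$. By the Funk--Hecke formula, $S$ acts on degree $l$ as the scalar
$$
\lambda_l=\alpha\,\E[\kappa(t)^kC_l(t)],
$$
where the radial factor $\alpha\asymp1$ does not depend on $l$.

We can choose $k$ so that the $\lambda_l$ are distinct. As $q\to\infty$, the moments of $\sqrt q\,t$ tend to the Gaussian moments, and $\sqrt{d_l}\,C_l(x/\sqrt q)$ tends to the normalized Hermite polynomial $H_l(x)$. By Wick's formula, $\E[H_\omega^3H_l]>0$. So $k=3$ gives $\lambda_l\asymp q^{(3\omega-l)/2}$, and these numbers differ by at least $1$ for large $q$.

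For each of the finitely many other $q$, take $k$ large. The function $|\kappa|$ is maximal only at $\pm1$, by the Cauchy--Schwarz inequality. The derivatives $C_l'(1)=l(l+q-2)/(q-1)$ are distinct. So, for $l\ne l'$, the even function $\kappa^k(C_l-C_{l'})$ has a constant sign near $\pm1$, and its expectation is nonzero for large $k$.

The kernel $\ip z{z'}^\omega$ also acts as a scalar, of size $q^{O(1)}$, on each degree. Lagrange interpolation gives a computable polynomial $\Pi$, of bounded degree and with coefficients of size $q^{O(1)}$, such that
\begin{equation}\label{eq:kernel}
\ip z{z'}^\omega=\psi(z)^\top\Pi(S)\psi(z').
\end{equation}

\paragraph{Step 2: the Gram matrix of the factors.}
Call a quantity \emph{small} if it is at most $(q/\beta)^Cn^{-c}$ outside an event of probability $O(\beta)$, where $C,c>0$ depend only on $\omega$. By Chebyshev's inequality, the errors of all sample moments of $Z$ of bounded order are small. We may also assume that $\max_i\|Z_i\|^2\lesssim q+\log(n/\beta)$.

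By Assumption \ref{B1}, $X_i$ is the image of $\psi(Z_i)$ under a fixed injective linear map. Whiten the data within their span, without centering. This gives $y_i=Q\hat\Psi^{-1/2}\psi(Z_i)$, where $\hat\Psi=n^{-1}\sum_i\psi(Z_i)\psi(Z_i)^\top$ and $Q$ is orthogonal. The generator enters only through $Q$. Put
$$
\hat S=n^{-2}\sum_{i,i'}\ip{y_i}{y_{i'}}^ky_iy_{i'}^\top .
$$
This is a quadratic function of the sample moments of order $k+1$ of the $y_i$. Hence $\hat\Psi-I$ and $Q^\top\hat SQ-S$ are small. By \eqref{eq:kernel}, the numbers $y_i^\top\Pi(\hat S)y_{i'}$ estimate $\ip{Z_i}{Z_{i'}}^\omega$ with uniformly small error.

For odd $\omega$, taking roots gives the $\ip{Z_i}{Z_{i'}}$ with small error, by H\"older continuity. For even $\omega$, it gives their absolute values. To find the signs, use
\begin{align*}
\E\ip Za^2\ip Zb^2\ip Zc^2={}&\|a\|^2\|b\|^2\|c\|^2+8\ip ab\ip bc\ip ca\\
&+2\big(\|a\|^2\ip bc^2+\|b\|^2\ip ac^2+\|c\|^2\ip ab^2\big).
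\end{align*}
Take $(a,b,c)=(Z_1,Z_i,Z_{i'})$ and replace the expectation by the sample average. The error is uniformly small, since it is controlled by the sixth sample moments. All terms except the triple product are functions of the absolute values, so we obtain $\ip{Z_1}{Z_i}\ip{Z_i}{Z_{i'}}\ip{Z_{i'}}{Z_1}$ with small error.

Keep only the first $n_0=\lceil n^{c'}\rceil$ observations, for a sufficiently small $c'>0$. With probability $1-O(\beta)$ they all satisfy $|\ip{Z_1}{Z_i}|\ge\beta^2/n_0$. Dividing by $|\ip{Z_1}{Z_i}\ip{Z_1}{Z_{i'}}|$ gives, with small error, the Gram matrix of the vectors $\mathrm{sign}\ip{Z_1}{Z_i}\,Z_i$. For even $\omega$ these signs do not change $Z_i^{\otimes\omega}$.

\paragraph{Step 3: regression.}
For either parity, factor the nearest positive semidefinite matrix of rank at most $q$ to the estimated $n_0\times n_0$ Gram matrix. By H\"older continuity of the matrix square root, this gives vectors $\hat Z_i$ and an orthogonal $O$ such that $\hat Z_i^{\otimes\omega}-(OZ_i)^{\otimes\omega}$ is uniformly small for $i\le n_0$.

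Let $\hat T_j\in V$ be the least squares coefficient of $X_{i,j}=\ip{T_j}{Z_i^{\otimes\omega}}$ on $\hat Z_i^{\otimes\omega}$, $i\le n_0$. For $\Theta\in V$, projection on the top Wiener chaos gives $\E\ip\Theta{Z^{\otimes\omega}}^2\ge\omega!\|\Theta\|_F^2$. So the normalized design matrix has a bounded inverse. It follows that $\hat T_j=MT_j$ for a linear map $M$ that does not depend on $j$, and that $\|M-O^{\otimes\omega}\|$ is small. Taking $C_\omega$ large makes this norm at most $\eta$ with probability at least $1-\beta$. \qed

\begin{thebibliography}{99}\small
\bibitem[Ahn et al.(2016)]{AMP} Ahn, K., Medarametla, D., and Potechin, A. (2016). Graph matrices: norm bounds and applications. arXiv:1604.03423.
\bibitem[Ahuja et al.(2023)]{Ahuja} Ahuja, K., Mahajan, D., Wang, Y., and Bengio, Y. (2023). Interventional causal representation learning. \emph{ICML}.
\bibitem[Anandkumar et al.(2014)]{AGHKT} Anandkumar, A., Ge, R., Hsu, D., Kakade, S., and Telgarsky, M. (2014). Tensor decompositions for learning latent variable models. \emph{J. Mach. Learn. Res.}, 15.
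\bibitem[Anderson et al.(2014)]{ABGRV} Anderson, J., Belkin, M., Goyal, N., Rademacher, L., and Voss, J. (2014). The more, the merrier: the blessing of dimensionality for learning large Gaussian mixtures. \emph{COLT}.
\bibitem[Bandeira et al.(2025)]{BLNH} Bandeira, A., Lucca, K., Nizi\'c-Nikolac, P., and van Handel, R. (2025). Matrix chaos inequalities and chaos of combinatorial type. arXiv:2412.18468.
\bibitem[Barbour(1986)]{Barbour} Barbour, A. (1986). Asymptotic expansions based on smooth functions in the central limit theorem. \emph{Probab. Theory Related Fields}, 72.
\bibitem[Bhaskara et al.(2014)]{BCMV} Bhaskara, A., Charikar, M., Moitra, A., and Vijayaraghavan, A. (2014). Smoothed analysis of tensor decompositions. \emph{STOC}.
\bibitem[Bhatia(1997)]{Bhatia} Bhatia, R. (1997). \emph{Matrix Analysis}. Springer.
\bibitem[Cardoso(1989)]{Cardoso} Cardoso, J.-F. (1989). Source separation using higher order moments. \emph{ICASSP}.
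\bibitem[Chen et al.(2022)]{CLL} Chen, S., Li, J., and Li, Y. (2022). Learning (very) simple generative models is hard. \emph{NeurIPS}.
\bibitem[Chen et al.(2023)]{CLLZ} Chen, S., Li, J., Li, Y., and Zhang, A. R. (2023). Learning polynomial transformations via generalized tensor decompositions. \emph{STOC}. Full version: arXiv:2204.04209.
\bibitem[de la Pe\~na and Gin\'e(1999)]{dlPG} de la Pe\~na, V. and Gin\'e, E. (1999). \emph{Decoupling: From Dependence to Independence}. Springer.
\bibitem[Erd\H{o}s et al.(2012)]{EYY} Erd\H{o}s, L., Yau, H.-T., and Yin, J. (2012). Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.}, 229.
\bibitem[Goodfellow et al.(2014)]{GAN} Goodfellow, I., et al. (2014). Generative adversarial nets. \emph{NeurIPS}.
\bibitem[Haagerup and Pisier(1993)]{HP} Haagerup, U. and Pisier, G. (1993). Bounded linear operators between $C^*$-algebras. \emph{Duke Math. J.}, 71.
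\bibitem[Kingma and Welling(2014)]{KW} Kingma, D. and Welling, M. (2014). Auto-encoding variational Bayes. \emph{ICLR}.
\bibitem[Kitaev(2024)]{Kitaev} Kitaev, A. (2024). Almost-idempotent quantum channels and approximate $C^*$-algebras. arXiv:2405.02434.
\bibitem[Leonov and Shiryaev(1959)]{LS} Leonov, V. and Shiryaev, A. (1959). On a method of calculation of semi-invariants. \emph{Theory Probab. Appl.}, 4.
\bibitem[Li and Dou(2020)]{LD} Li, Y. and Dou, Z. (2020). Making method of moments great again? How can GANs learn distributions. arXiv:2003.04033.
\bibitem[Moitra and Wein(2019)]{MW} Moitra, A. and Wein, A. (2019). Spectral methods from tensor networks. \emph{STOC}.
\bibitem[Nourdin and Peccati(2010)]{NP} Nourdin, I. and Peccati, G. (2010). Cumulants on the Wiener space. \emph{J. Funct. Anal.}, 258.
\bibitem[Rudelson(1999)]{Rudelson} Rudelson, M. (1999). Random vectors in the isotropic position. \emph{J. Funct. Anal.}, 164.
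\bibitem[Yalcin and Amemiya(2001)]{YA} Yalcin, I. and Amemiya, Y. (2001). Nonlinear factor analysis as a statistical method. \emph{Statist. Sci.}, 16.
\bibitem[Yu et al.(2015)]{YWS} Yu, Y., Wang, T., and Samworth, R. (2015). A useful variant of the Davis--Kahan theorem for statisticians. \emph{Biometrika}, 102.
\end{thebibliography}

\end{document}
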